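# Exponential Independent Systems of Word Equations and the Hardness of Testing Tree-to-String Functions

Claude

*Autonomous unpublished manuscript*

## Abstract

Functions that build strings by concatenation can be tested, compared and learned from finitely many examples, because every system of word equations is equivalent to a finite subsystem. The number of examples needed is governed by the size of *independent* systems, in which no equation follows from the others. Since 1994, the largest known independent systems in $n$ unknowns have had $\Theta(n^4)$ equations.

We construct independent systems of $2^{n-2}$ equations in $n$ unknowns, in free monoids and in free semigroups. It follows that the smallest test set of a language can be exponential in the size of its alphabet. Likewise, learning a single-state tree-to-string transducer on a given domain can require a number of queries exponential in the number of constructors.

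A refinement of the construction shows that concatenation alone can compute the conjunction of any number of bits. We derive two lower bounds for transducer equivalence from it.

First, equivalence of total deterministic top-down tree-to-string transducers is PSPACE-hard, already on monadic trees. This special case is the HDT0L sequence equivalence problem.

Second, equivalence of deterministic copyless streaming string transducers is not in NL. Under the Exponential Time Hypothesis it cannot be decided in time $n^{o(\log n/\log\log n)}$, and so has no polynomial-time algorithm.

**Keywords:** word equations, test sets, transducer equivalence, active learning

## 1 Introduction

A recursive printing function is determined by the string constants that it places around its recursive calls. Each input/output example is a word equation whose unknowns are these constants. An example is redundant when its equation follows from the equations of the other examples.

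Mayer, Hamza and Kunčak [23] used this view to synthesize single-state sequential tree-to-string transducers (1STSs). Their guarantees rest on *test sets*: subsets $T$ of a language $L$ such that morphisms agreeing on $T$ agree on $L$. They proved that context-free grammars have test sets of cubic size, and proposed their results as a basis for richer classes of transducers. How far such guarantees extend depends on a basic question: *how many word equations in $n$ unknowns can be irredundant at the same time?*

A system with no redundant equation is called independent. Ehrenfeucht's conjecture, in the form given by Culik and Karhumäki [6], says that independent systems are finite. It was proved by Albert and Lawrence [1] and by Guba [10], with no bound in terms of $n$. In 1994, Karhumäki and Plandowski [16] built independent systems of size $\Theta(n^4)$ in free monoids and $\Theta(n^3)$ in free semigroups. Later work improved the constant [18]. Nowotka and Saarela [25] record $\Omega(n^4)$ as the best known lower bound, and count the maximal size among the main open questions of combinatorics on words.

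We show that no polynomial bound exists. Given a balanced independent system, we obtain one with twice as many equations by adding a single unknown.

The same mechanism gives lower bounds for deciding equivalence. Equivalence of deterministic top-down tree-to-string transducers is decidable [27]. For partial transducers, comparing the domains is already hard [22]. For total transducers, where only the outputs can differ, we know of no earlier result that excluded a polynomial-time algorithm. The situation was the same for deterministic copyless streaming string transducers, whose equivalence problem has been known to lie in PSPACE since 2011 [3, 24]. We exclude such algorithms for both models, under standard complexity assumptions.

### Contributions

We prove the following results.

1. There are independent systems of $2^{n-2}$ equations in $n$ unknowns, even if the unknowns must be nonempty (Section 5).
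2. There is a language of $2^{n-4}$ words over $n$ letters whose only test set is the language itself. Learning a 1STS on the corresponding domain requires $2^{n-4}$ queries (Section 6).
3. For every $k$, there is a concatenation of pieces, each depending on at most one of $k$ bits, whose value is the same for all assignments but one (Section 7).
4. Equivalence of total top-down tree-to-string transducers is PSPACE-hard on monadic trees, and coNP-hard with a single unary input symbol (Section 8.1).
5. Equivalence of deterministic copyless streaming string transducers is not in NL, and needs time $n^{\Omega(\log n/\log\log n)}$ under the Exponential Time Hypothesis (Section 8.2).
6. Multiple context-free grammars, unlike context-free grammars, do not have test sets of polynomial size (Section 9).

All of these are lower bounds. We do not settle whether the size of independent systems is bounded by some function of $n$. Proofs follow their statements, except for two standard encodings that appear in Appendix A.

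## 2 Example Run of the Construction

We begin with the single equation $pq=qp$, which fails for $p=\mathtt a$ and $q=\mathtt b$. These two values stay fixed throughout the example.

With a third unknown $x$, consider the equations

$$
\underbrace{x\cdot qp\cdot pqpq}_{u_1}=\underbrace{pqpq\cdot qp\cdot x}_{v_1},
\qquad
\underbrace{x\cdot qp\cdot pq}_{u_2}=\underbrace{pq\cdot qp\cdot x}_{v_2}.
$$

The value $x=\mathtt{ab}$ violates only the first, and $x=\mathtt{abab}$ violates only the second.

To continue, we rewrite the two equations so that they share a side. Put

$$B=u_1u_2,\qquad G_1=v_1u_2,\qquad G_2=u_1v_2.$$

Then $G_i=B$ is equivalent to $u_i=v_i$. For each of the two values of $x$, let $\beta$ be the resulting value of $B$, and give a fourth unknown $y$ the value $\beta$ or $\beta^2$. We obtain four assignments and four equations.

| $(x,y)$ | $yG_1B^2=B^2G_1y$ | $yG_1B=BG_1y$ | $yG_2B^2=B^2G_2y$ | $yG_2B=BG_2y$ |
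|---|---|---|---|---|
| $(\mathtt{ab},\beta)$ | **fails** | same | power | power |
| $(\mathtt{ab},\beta^2)$ | same | **fails** | power | power |
| $(\mathtt{abab},\beta)$ | power | power | **fails** | same |
| $(\mathtt{abab},\beta^2)$ | power | power | same | **fails** |

An entry "power" means that $G_i$ evaluates to $\beta$, so both sides are the same power of $\beta$. An entry "same" means that the two factors being exchanged have the same value. Each assignment violates exactly one equation, so the four equations are independent.

## 3 Discussion

### 3.1 Why One New Unknown Suffices

On the assignments above, the equation $yG_iB^f=B^fG_iy$ expresses the disjunction

$$G_i=B\quad\text{or}\quad y=B^f.$$

In a free group, a commutator provides such a disjunction at no cost. Without inverses, disjunctions can be expressed using auxiliary unknowns [15]. The values of those unknowns depend on the equations being combined, so each disjunction needs its own, and nothing is gained.

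The shared side $B$ avoids this problem. Every $G_i$ that satisfies its equation takes the same value $\beta$. One power of $\beta$ commutes with all of them, so one unknown serves the whole system.

### 3.2 Challenges in Obtaining Hardness Results

In Section 2, the value of $y$ depends on both binary choices, since $\beta$ depends on $x$. A transducer that simulates $k$ automata side by side cannot form such values directly. Each piece of its output sees only one of the automata.

We therefore need the shared side to have a value that depends on none of the choices. In Section 7 we arrange that its value is a periodic word with exactly one exceptional block. The position of that block is an affine function of the bits. Padding on both sides, one bit at a time, then moves the block to a fixed position.

## 4 Notation

We write $\varepsilon$ for the empty word, $|w|$ for the length of $w$, and $[m]$ for $\{1,\dots,m\}$. For a condition $C$, the number $\mathbf 1[C]$ is $1$ if $C$ holds and $0$ otherwise. The output alphabet in all our constructions is $\Gamma=\{\mathtt a,\mathtt b\}$. A morphism is *nonerasing* if it maps no letter to $\varepsilon$. All DFAs have total transition functions.

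### 4.1 Equations and Test Sets

An *equation* over a finite set $X$ of unknowns is a pair of nonempty words over $X$, written $u=v$. Equations contain no constants. A morphism $h:X^*\to\Gamma^*$ *solves* the equation if $h(u)=h(v)$.

An equation is *balanced* if each unknown occurs equally often on its two sides. In that case $|h(u)|=|h(v)|$ for every $h$. A system is balanced if all its equations are.

A system $(E_i)_{i\in I}$ is *independent* if there are morphisms $(h_j)_{j\in I}$, called *witnesses*, such that

$$h_j\text{ solves }E_i\iff i\ne j.$$

Equivalently, removing any equation enlarges the set of solutions. The equations of an independent system are pairwise distinct. If the witnesses are nonerasing, the system is also independent in the free semigroup $\Gamma^+$.

A *test set* of $L\subseteq X^*$ is a set $T\subseteq L$ such that any two morphisms into a free monoid that agree on $T$ agree on $L$.

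### 4.2 Transducers

A *1STS* [23] assigns words $u_0,\dots,u_r$ to each constructor $f$ of arity $r$. It computes the function

$$\tau(f(t_1,\dots,t_r))=u_0\,\tau(t_1)\,u_1\cdots\tau(t_r)\,u_r.$$

We identify a word $\alpha_1\cdots\alpha_n$ with the monadic tree $\alpha_1(\cdots\alpha_n(\mathsf{nil})\cdots)$. Every morphism $g$ is then computed by a 1STS: assign $(g(\alpha),\varepsilon)$ to $\alpha$, and $\varepsilon$ to $\mathsf{nil}$.

An *HDT0L system* over an input alphabet $\Sigma$ consists of:

- a finite set $Q$ of states and an initial state $q_0$;
- a morphism $g_\alpha:Q^*\to Q^*$ for each $\alpha\in\Sigma$;
- a morphism $\mathrm{out}:Q^*\to\Gamma^*$.

On input $\alpha_1\cdots\alpha_n$ it outputs $\mathrm{out}(g_{\alpha_n}(\cdots g_{\alpha_1}(q_0)\cdots))$. Such a system is a total deterministic top-down tree-to-string transducer on monadic trees: if $g_\alpha(q)=q_1\cdots q_l$, its rule is $q(\alpha(t))\to q_1(t)\cdots q_l(t)$. When $|\Sigma|=1$ it is called an *HD0L system*.

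A *stateless copyless streaming string transducer* (SST) consists of:

- a finite set $R$ of registers, each with an initial value in $\Gamma^*$;
- for each input letter, a simultaneous assignment of a word over $R\cup\Gamma$ to every register, in which each register occurs at most once among all right-hand sides;
- an output word over $R\cup\Gamma$, in which each register occurs at most once.

The output word is evaluated after the input has been read. The usual deterministic copyless SSTs [3] have control states and initially empty registers. They simulate our model with one extra state that loads the initial values, so our lower bounds apply to them.

Two transducers are *equivalent* if they compute the same function.

## 5 Independent Systems of Exponential Size

We first make all equations of a system share a side.

**Lemma 5.1.** *Let $(u_i=v_i)_{i\in[m]}$ be a balanced independent system over $X$, with witnesses $h_1,\dots,h_m$. There are nonempty words $B,G_1,\dots,G_m$ over $X$ such that, for all $i,j\in[m]$,*

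$$|h_j(G_i)|=|h_j(B)|,\qquad\text{and}\qquad h_j(G_i)=h_j(B)\iff i\ne j.$$

*Proof.* Let

$$B=u_1\cdots u_m,\qquad G_i=u_1\cdots u_{i-1}\,v_i\,u_{i+1}\cdots u_m.$$

The lengths agree because $u_i=v_i$ is balanced. After cancelling the common prefix and suffix, $h_j(G_i)=h_j(B)$ becomes $h_j(v_i)=h_j(u_i)$. This holds exactly when $i\ne j$. ∎

**Lemma 5.2 (Doubling).** *If there is a balanced independent system of $m$ equations in $n$ unknowns, then there is one of $2m$ equations in $n+1$ unknowns. Each new witness extends an old witness, and is nonerasing if the old one is.*

*Proof.* Take $B$ and $G_1,\dots,G_m$ from Lemma 5.1, and let $x$ be a new unknown. For $i\in[m]$ and $e\in\{1,2\}$, define the balanced equation

$$E_{i,e}:\qquad x\,G_i\,B^{3-e}=B^{3-e}\,G_i\,x.$$

For $j\in[m]$ and $d\in\{1,2\}$, extend $h_j$ to a morphism $h_{j,d}$ by

$$h_{j,d}(x)=h_j(B)^d.$$

If $h_j$ is nonerasing, so is $h_{j,d}$.

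Fix $(i,e)$ and $(j,d)$. Write $\beta=h_j(B)$, $\gamma=h_j(G_i)$ and $f=3-e$. Then $h_{j,d}$ solves $E_{i,e}$ if and only if

$$\beta^d\gamma\beta^f=\beta^f\gamma\beta^d.\tag{1}$$

There are three cases.

- If $i\ne j$, then $\gamma=\beta$, and both sides of (1) equal $\beta^{d+f+1}$.
- If $i=j$ and $d\ne e$, then $d=f$, and (1) holds trivially.
- If $i=j$ and $d=e$, then $\{d,f\}=\{1,2\}$. Cancelling $\beta$ at both ends reduces (1) to $\gamma\beta=\beta\gamma$. This is false, because $\beta$ and $\gamma$ are different words of the same length.

Thus $h_{j,d}$ solves $E_{i,e}$ exactly when $(i,e)\ne(j,d)$. ∎

**Theorem 5.3.** *For every $n\ge2$, there is a balanced independent system of $2^{n-2}$ equations in $n$ unknowns, with nonerasing witnesses.*

*Proof.* For $n=2$, take the equation $pq=qp$ with the witness $p\mapsto\mathtt a$, $q\mapsto\mathtt b$. Apply Lemma 5.2 $n-2$ times. ∎

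A common variant of the problem asks that the system have a *nonperiodic* solution, one whose values are not all powers of one word. All our witnesses map $p$ to $\mathtt a$ and $q$ to $\mathtt b$, so they are nonperiodic. Deleting one equation leaves $2^{n-2}-1$ independent equations, and the witness of the deleted equation solves them all.

**Remark 5.4.** In a recent preprint, Hamai [11, Theorem 1] gives an independent system of four equations in three unknowns with nonerasing witnesses. The four equations displayed there are balanced. Starting from that system, Lemma 5.2 gives $2^{n-1}$ equations for all $n\ge3$. Nothing below depends on this improvement.

## 6 Test Sets and Learning on Arbitrary Domains

In learning from examples, one side of each equation is a fixed output string. Two more letters bring our systems into this form.

**Theorem 6.1.** *Let $n\ge4$ and $m=2^{n-4}$. Over an alphabet of $n$ letters, there are distinct words $t_1,\dots,t_m$ and morphisms $g_0,g_1,\dots,g_m$ into $\Gamma^*$ such that*

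$$g_j(t_i)=g_0(t_i)\iff i\ne j\qquad(i,j\in[m]).$$

*In particular, the only test set of $L=\{t_1,\dots,t_m\}$ is $L$.*

*Proof.* Apply Theorem 5.3 with a set $X$ of $n-2$ unknowns, and then Lemma 5.1. Put $\beta_j=h_j(B)$ and $W=\beta_1\cdots\beta_m$. With two new letters $l$ and $r$, define $t_i=l\,G_i\,r$.

Let $g_0$ map $l$ to $W$ and erase all other letters. Then $g_0(t_i)=W$ for all $i$. For $j\in[m]$, let $g_j$ agree with $h_j$ on $X$, and set

$$g_j(l)=\beta_1\cdots\beta_{j-1},\qquad g_j(r)=\beta_{j+1}\cdots\beta_m.$$

Then $g_j(t_i)=W$ if and only if $h_j(G_i)=\beta_j$, that is, if and only if $i\ne j$.

The morphism $g_j$ separates $t_j$ from every other $t_i$, so the words are distinct. The pair $g_0,g_j$ shows that a subset of $L$ omitting $t_j$ is not a test set. ∎

The morphism $g_0$ is the same for every $j$. The bound therefore also holds when the examples are chosen adaptively.

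**Corollary 6.2.** *For every $n\ge4$, there is a finite domain $D$ of trees over $n$ unary constructors and one leaf with the following property. Any deterministic learner that identifies every 1STS up to equivalence on $D$, by asking for the outputs of trees in $D$, needs $2^{n-4}$ queries in the worst case.*

*Proof.* Take $D=L$, and view $g_0,\dots,g_m$ as 1STSs. Run the learner with target $g_0$. If it never asks for $t_j$, it receives the same answers with target $g_j$ and returns the same transducer. Since $g_0(t_j)\ne g_j(t_j)$, this transducer is wrong for one of the two targets. ∎

The algorithms of [23] use a number of queries polynomial in the size of an automaton for the domain. By Corollary 6.2, that parameter cannot be replaced by the size of the signature on general domains.

## 7 Computing Conjunctions by Concatenation

An *instruction* over bits $z_1,\dots,z_k$ is either a letter $c\in\Gamma$ or a triple $(c,r,\sigma)\in\Gamma\times[k]\times\{0,1\}$. A *program* is a word of instructions. Its *value* $P(z)$ at $z\in\{0,1\}^k$ is obtained by keeping the plain letters, and replacing each $(c,r,\sigma)$ by $c$ if $z_r=\sigma$ and by $\varepsilon$ otherwise.

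For $w=c_1\cdots c_l\in\Gamma^*$, we write $\langle w\mid z_r=\sigma\rangle$ for the program $(c_1,r,\sigma)\cdots(c_l,r,\sigma)$. Its value is $w$ if $z_r=\sigma$, and $\varepsilon$ otherwise.

To compute the conjunction of the bits by induction, we detect every possible value of their sum.

**Theorem 7.1.** *For every $k\ge0$, there are distinct words $w_k,w_k'\in\Gamma^*$ of length $(2k)!/k!$ and programs $P_{k,0},\dots,P_{k,k}$ such that, for all $z\in\{0,1\}^k$,*

$$
P_{k,t}(z)=\begin{cases}w_k'&\text{if }z_1+\dots+z_k=t,\\ w_k&\text{otherwise.}\end{cases}
$$

*Proof.* For $k=0$, take $w_0=\mathtt a$, $w_0'=\mathtt b$ and $P_{0,0}=\mathtt b$.

Assume the claim for $k$, and abbreviate $w=w_k$ and $w'=w_k'$. Define

$$w_{k+1}=w^{2k}\,w'\,w^{2k+1},\qquad w_{k+1}'=w^{2k+1}\,w'\,w^{2k}.\tag{2}$$

Both words consist of $4k+2$ blocks of length $|w|$, and they differ in block $2k+1$. Their length is $(4k+2)\,(2k)!/k!=(2k+2)!/(k+1)!$.

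For $0\le i\le k$ and $0\le t\le k+1$, let

$$
S_{i,t}=\begin{cases}
\langle w\mid z_{k+1}=0\rangle\;P_{k,i}\;\langle w\mid z_{k+1}=1\rangle&\text{if }t=i,\\
\langle w\mid z_{k+1}=1\rangle\;P_{k,i}\;\langle w\mid z_{k+1}=0\rangle&\text{if }t=i+1,\\
P_{k,i}\;w&\text{otherwise.}
\end{cases}
$$

In each case, the value of $S_{i,t}$ is the value of $P_{k,i}$ together with one copy of $w$. That copy is on the left if $i+z_{k+1}=t$, and on the right otherwise. Now set

$$
P_{k+1,t}=\Big(\prod_{r=1}^k\langle w\mid z_r=0\rangle^2\Big)\;S_{0,t}S_{1,t}\cdots S_{k,t}\;\Big(\prod_{r=1}^k\langle w\mid z_r=1\rangle^2\Big).\tag{3}
$$

Fix $z\in\{0,1\}^{k+1}$, and put $s=z_1+\dots+z_k$ and $d=\mathbf 1[s+z_{k+1}=t]$. The two products in (3) have values $w^{2(k-s)}$ and $w^{2s}$. By the induction hypothesis, $S_{i,t}$ has value $w^2$ for $i\ne s$, and $S_{s,t}$ has value $w^dw'w^{1-d}$. Hence

$$
P_{k+1,t}(z)=w^{2(k-s)}\cdot w^{2s}\cdot w^dw'w^{1-d}\cdot w^{2(k-s)}\cdot w^{2s}=w^{2k+d}\,w'\,w^{2k+1-d}.
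$$

By (2), this is $w_{k+1}'$ if $d=1$, and $w_{k+1}$ if $d=0$. ∎

We write $\mathrm{AND}_k$ for $P_{k,k}$. Its value is $w_k'$ when all bits are $1$, and $w_k$ on every other assignment.

**Example 7.2.** For $k=1$ we have $w=\mathtt{ba}$ and $w'=\mathtt{ab}$. The programs $P_{1,0}$ and $P_{1,1}$ have values $\mathtt a^{1-z_1}\mathtt b\,\mathtt a^{z_1}$ and $\mathtt a^{z_1}\mathtt b\,\mathtt a^{1-z_1}$. Therefore

$$
\mathrm{AND}_2(z)=w^{2(1-z_1)}\cdot\big(\mathtt a^{1-z_1}\mathtt b\,\mathtt a^{z_1}\big)\,w\cdot w^{z_2}\big(\mathtt a^{z_1}\mathtt b\,\mathtt a^{1-z_1}\big)\,w^{1-z_2}\cdot w^{2z_1}.
$$

This equals $w^2w'w^3$ for $z=00,01,10$, and $w^3w'w^2$ for $z=11$.

These programs are long, but they have short descriptions.

**Lemma 7.3.** *Let $k\ge1$.*

1. *The program $\mathrm{AND}_k$ has at most $2(2k)^k$ instructions.*
2. *In time polynomial in $k$, one can construct disjoint alphabets $N_0,\dots,N_k$, a substitution $\varphi$, and letters $\pi,\omega\in N_k$ with the following properties:*
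   - *$N_0$ is the set of instructions, and each $N_i$ has $O(k)$ letters;*
   - *$\varphi$ maps each letter of $N_{i+1}$ to a word of length $O(k)$ over $N_i$;*
   - *$\varphi^k(\pi)=\mathrm{AND}_k$ and $\varphi^k(\omega)=w_k$.*

*Proof.* Every instruction contributes a letter at $z=0^k$ or at $z=1^k$. Both values have length $(2k)!/k!\le(2k)^k$. This proves the first claim.

For the second claim, the *programs of level $i$* are:

- the programs $P_{i,t}$ for $0\le t\le i$;
- the words $w_i$ and $w_i'$;
- the programs $\langle w_i\mid z_r=\sigma\rangle$ and $\langle w_i'\mid z_r=\sigma\rangle$, for $r\in[k]$ and $\sigma\in\{0,1\}$.

Those of level $0$ are single instructions. For $i\ge1$, let $N_i$ contain a name for each program of level $i$. Equations (2) and (3) express every program of level $i+1$ as a concatenation of $O(k)$ programs of level $i$. For the programs in the third group, attach the condition to every factor in (2). These expressions define $\varphi$. Take $\pi$ and $\omega$ to be the names of $P_{k,k}$ and $w_k$. ∎

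## 8 Hardness of Equivalence

We reduce from the *intersection problem*: given DFAs $A_1,\dots,A_k$ over $\Sigma$, decide whether some word is accepted by all of them. This problem is PSPACE-complete [19], and it is NP-hard when $|\Sigma|=1$ [9, 29].

Write $A_r=(Q_r,\iota_r,\delta_r,F_r)$, where $\iota_r$ is the initial state. For $x\in\Sigma^*$, define $z(x)\in\{0,1\}^k$ by $z(x)_r=\mathbf 1[A_r\text{ accepts }x]$. Theorem 7.1 gives

$$\mathrm{AND}_k(z(x))\ne w_k\iff\text{all of }A_1,\dots,A_k\text{ accept }x.\tag{4}$$

In both reductions below, each conditional instruction runs its own copy of one automaton.

### 8.1 Total Top-Down Transducers

**Lemma 8.1.** *Given DFAs $A_1,\dots,A_k$ over $\Sigma$, with $k\ge1$, one can construct in polynomial time two HDT0L systems over $\Sigma$ that have $O(k^2+\sum_r|Q_r|)$ states and differ only in their initial state. Their outputs differ exactly on the words $yx$ such that $|y|=k$ and all the DFAs accept $x$.*

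*Proof.* Take $N_0,\dots,N_k$, $\varphi$, $\pi$ and $\omega$ from Lemma 7.3. The states are:

- the letters of $N_1\cup\dots\cup N_k$;
- the letters $c\in\Gamma$;
- the tuples $(c,r,\sigma,q)$, where $(c,r,\sigma)$ is an instruction and $q\in Q_r$.

We identify the instruction $(c,r,\sigma)$ with the state $(c,r,\sigma,\iota_r)$, so that $N_0$ is a set of states. For $\alpha\in\Sigma$, define $g_\alpha$ and $\mathrm{out}$ as follows.

| state | image under $g_\alpha$ | image under $\mathrm{out}$ |
|---|---|---|
| $\nu\in N_1\cup\dots\cup N_k$ | $\varphi(\nu)$ | $\varepsilon$ |
| $c\in\Gamma$ | $c$ | $c$ |
| $(c,r,\sigma,q)$ | $(c,r,\sigma,\delta_r(q,\alpha))$ | $c$ if $\mathbf 1[q\in F_r]=\sigma$, otherwise $\varepsilon$ |

The first system starts in $\pi$ and the second in $\omega$.

After $i<k$ input letters, both systems hold words over $N_{k-i}$, and both output $\varepsilon$. After exactly $k$ letters, they hold $\mathrm{AND}_k$ and $w_k$.

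Reading a further word $x$ leaves the plain letters unchanged. It replaces each $(c,r,\sigma,\iota_r)$ by $(c,r,\sigma,q)$, where $q$ is the state reached by $A_r$ on $x$. The two outputs are therefore $\mathrm{AND}_k(z(x))$ and $w_k$, and the claim follows from (4). ∎

**Theorem 8.2.** *Equivalence of HDT0L systems is PSPACE-hard. Hence so is equivalence of total deterministic top-down tree-to-string transducers, even on monadic trees and with two output letters. Equivalence of HD0L systems is coNP-hard.*

*Proof.* The two systems of Lemma 8.1 are equivalent if and only if the intersection is empty. PSPACE is closed under complement, and the reduction preserves the input alphabet. ∎

Filiot and Reynier [8] reduce HDT0L equivalence in linear time to equivalence of deterministic *copyful* SSTs, in which registers may be duplicated. That problem is therefore PSPACE-hard too.

The construction also shows that two HD0L systems cannot be compared by checking a polynomial number of initial outputs.

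**Corollary 8.3.** *For infinitely many $n$, there are two inequivalent HD0L systems with $n$ states whose shortest distinguishing input has length $2^{\Omega(\sqrt{n\log n})}$.*

*Proof.* Let $p_1,\dots,p_k$ be the first $k$ primes. Let $A_r$ be the unary DFA with $p_r$ states that accepts the lengths congruent to $-1$ modulo $p_r$. By Lemma 8.1, the shortest distinguishing input has length $k+p_1\cdots p_k-1\ge k!$. Since $p_k=O(k\log k)$, the number of states is $n=O(k^2\log k)$. Hence $\log k!=\Omega(k\log k)=\Omega(\sqrt{n\log n})$. ∎

### 8.2 Copyless Streaming String Transducers

The previous reduction uses copying to expand the short description of $\mathrm{AND}_k$. For copyless transducers we write the program out in full.

**Lemma 8.4.** *Given DFAs $A_1,\dots,A_k$ of total size $N$, one can construct a stateless copyless SST of size $O((2k)^kN)$ that computes $x\mapsto\mathrm{AND}_k(z(x))$. The construction takes time polynomial in $(2k)^kN$. This SST computes the constant function $w_k$ if and only if the DFAs accept no common word.*

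*Proof.* Consider a position $p$ of $\mathrm{AND}_k$ that carries an instruction $(c,r,\sigma)$. Introduce a register $R_{p,q}$ for every $q\in Q_r$. Initially $R_{p,\iota_r}$ contains $c$, and the other registers for $p$ are empty. On input letter $\alpha$, perform the updates

$$R_{p,q'}:=\prod_{q\,:\,\delta_r(q,\alpha)=q'}R_{p,q}\qquad(q'\in Q_r),$$

with the factors in any fixed order. Since $A_r$ is deterministic, each register occurs exactly once on the right-hand sides.

By induction on the input, $R_{p,q}$ contains $c$ if $q$ is the current state of $A_r$, and is empty otherwise.

The output word is obtained from $\mathrm{AND}_k$ by keeping the plain letters and replacing the instruction at each such position $p$ by

$$\prod_{q\,:\,\mathbf 1[q\in F_r]=\sigma}R_{p,q}.$$

It uses every register at most once, and after input $x$ it evaluates to $\mathrm{AND}_k(z(x))$. The size and time bounds follow from Lemma 7.3, and the last claim follows from (4). ∎

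We use the Exponential Time Hypothesis (ETH) [14] through its consequence that 3-SAT on $v$ variables cannot be decided in time $2^{o(v)}$.

**Theorem 8.5.** *Consider the equivalence problem for deterministic copyless SSTs, and let $n$ be the size of the instance.*

1. *Under ETH, the problem cannot be decided in time $n^{o(\log n/\log\log n)}$.*
2. *Unconditionally, the problem is not in NL.*

*Both statements hold even if one of the two transducers outputs a fixed word.*

*Proof.* For the first claim, take a 3-SAT formula on $v$ variables, and let $k=\lceil\sqrt{v/\log v}\,\rceil$. Lemma A.1 gives $k$ DFAs of total size $2^{v/k}v^{O(1)}$ that accept a common word exactly when the formula is satisfiable. Lemma 8.4 turns them into an equivalence instance of size $n$, where

$$\log n=O(k\log k+v/k+\log v)=O\big(\sqrt{v\log v}\,\big).$$

The construction takes time $2^{o(v)}$. Since $\log^2n/\log\log n=O(v)$, an algorithm with the stated running time would decide satisfiability in time $2^{o(v)}$.

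For the second claim, let $k(m)=\lceil\sqrt{\log m}\,\rceil$ and $s(m)=k(m)\lceil\log m\rceil$. The function $s$ is space-constructible, and $\log m=o(s(m))$. By the nondeterministic space hierarchy theorem, some language $K\in\mathrm{NSPACE}(s)$ is not in NL.

Lemma A.2 maps an input of length $m$, in logarithmic space, to $k=k(m)$ DFAs. They accept a common word exactly when the input belongs to $K$. For this value of $k$, the construction of Lemma 8.4 also runs in logarithmic space. Indeed, $\mathrm{AND}_k$ and $w_k$ can be listed by a depth-first expansion of $\varphi^k(\pi)$ and $\varphi^k(\omega)$. The stack and the position counter take $O(k\log k)=O(\log m)$ bits.

Thus $K$ reduces in logarithmic space to inequivalence. Since NL is closed under complement [13, 30], equivalence is not in NL. ∎

## 9 Test Sets for Multiple Context-Free Grammars

In a *multiple context-free grammar* [28], a nonterminal derives tuples of words. A rule forms a new tuple by concatenating terminals and components of tuples already derived, using each component at most once. The *dimension* is the largest length of a tuple, and dimension one gives the context-free languages. The size of a grammar is the total length of its rules.

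**Theorem 9.1.** *For all $k,M\ge1$, there is a multiple context-free grammar of dimension at most $2(2k)^k$ and size $O(k(2k)^kM)$ whose language has no test set with fewer than $M^k$ words. Consequently, there are grammars of arbitrarily large size $n$ whose test sets all have $n^{\Omega(\log n/\log\log n)}$ words.*

*Proof.* For $i=(i_1,\dots,i_k)\in[M]^k$, obtain a word $t_i$ from $\mathrm{AND}_k$ by replacing every instruction $(c,r,\sigma)$ with a letter $(c,r,\sigma,i_r)$. Let $L=\{t_i\mid i\in[M]^k\}$.

For $j\in\{0,\dots,M\}^k$, let $g_j$ be the morphism that fixes $\mathtt a$ and $\mathtt b$ and satisfies

$$
g_j(c,r,\sigma,e)=\begin{cases}c&\text{if }\mathbf 1[e=j_r]=\sigma,\\ \varepsilon&\text{otherwise.}\end{cases}
$$

Then $g_j(t_i)=\mathrm{AND}_k(z)$, where $z_r=\mathbf 1[i_r=j_r]$. This value is $w_k'$ if $i=j$, and $w_k$ otherwise. In particular, the $M^k$ words $t_i$ are distinct. For $j\in[M]^k$, the morphisms $g_j$ and $g_{(0,\dots,0)}$ disagree on $t_j$ and on no other word of $L$. So the only test set of $L$ is $L$.

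To generate $L$, let $d$ be the length of $\mathrm{AND}_k$, and use nonterminals $Y_0,\dots,Y_k$ of dimension $d$. The nonterminal $Y_0$ derives a single tuple. Its component $p$ is instruction $p$ of $\mathrm{AND}_k$ if that instruction is a plain letter, and $\varepsilon$ otherwise. For $r\in[k]$ and $e\in[M]$, add the rule

$$Y_r(y_1\xi_1,\dots,y_d\xi_d)\leftarrow Y_{r-1}(y_1,\dots,y_d).$$

Here $\xi_p=(c,r,\sigma,e)$ if instruction $p$ has the form $(c,r,\sigma)$, and $\xi_p=\varepsilon$ otherwise. The start rule is $S(y_1\cdots y_d)\leftarrow Y_k(y_1,\dots,y_d)$. This grammar generates $L$ and has size $O(kMd)$.

For the last claim, take $M=(2k)^k$. The size $n$ then satisfies $\log n=\Theta(k\log k)$, and $M^k=n^{\Omega(k)}=n^{\Omega(\log n/\log\log n)}$. ∎

## 10 Related Work

The closest work is the construction of Karhumäki and Plandowski [16], refined by Karhumäki and Saarela [18]. Their equations also hold for all but one witness because certain words commute. They combine a fixed number of choices, which gives a polynomial bound of fixed degree. Lemma 5.2 allows any number of choices to be combined.

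The ingredients of that lemma are familiar. Merging balanced equations by concatenation is standard. Equations of the shape $xGB=BGx$ occur in the study of one-unknown equations, for instance in the example with exactly two solutions due to Laine and Plandowski [20]. The step we add is to give all equations a shared side, so that one unknown serves all of them and the construction can be repeated. In free groups, where commutators are available, independent systems in a fixed number of unknowns can be arbitrarily large [2].

For three unknowns, Nowotka and Saarela [25] proved that an independent system has at most 18 equations. Hamai [11] found one with four equations and announced that four is optimal. Saarela [26] and Holub and Žemlička [12] give upper bounds that concern solutions of maximal rank and depend on the lengths of the equations.

### 10.1 Equivalence of Transducers

Decidability of HDT0L equivalence is due to Culik and Karhumäki [7]. Seidl, Maneth and Kemper [27] extended it to all deterministic top-down tree-to-string transducers. Filiot and Reynier [8] relate the HDT0L problem to copyful SSTs, and polynomial automata [5] give an Ackermannian upper bound for it. The PSPACE upper bound for copyless SSTs is due to Alur and Černý [3]. See [22, 24] for surveys.

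Our programs are programs over a monoid in the sense of Barrington [4], who computes conjunctions in groups using commutators. Theorem 7.1 computes them in a free monoid, where no cancellation is available. The encodings in Appendix A follow the method of Kozen [19] and its refinement to few automata by Lange and Rossmanith [21].

### 10.2 Test Sets

Karhumäki, Plandowski and Rytter [17] proved that context-free grammars have test sets of polynomial size. Mayer, Hamza and Kunčak [23] lowered the bound to the optimal cubic one. Both proofs use a lemma on words built from four nested binary choices: morphisms that agree on fifteen of the sixteen words also agree on the last. The construction of Theorem 9.1 with $M=2$ shows that no number of choices makes this lemma true when the choices may be interleaved arbitrarily.

## 11 Conclusion

Independent systems of word equations can be exponentially large in the number of unknowns. The polynomial guarantees for testing and learning in [23] therefore depend on context-free structure. They fail for arbitrary domains measured by their signature, and the test set bound fails for multiple context-free grammars. The same phenomenon makes equivalence PSPACE-hard for total tree-to-string transducers and, under ETH, rules out polynomial time for copyless streaming string transducers.

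Matching upper bounds remain open. We do not know whether independent systems in $n$ unknowns have size $2^{O(n)}$, or even bounded size for fixed $n\ge4$. We also do not know whether HDT0L equivalence is in PSPACE, or whether equivalence of copyless SSTs can be decided in quasipolynomial time.

## A Encodings by a Small Number of Automata

**Lemma A.1.** *Given a 3-SAT formula on $v$ variables without repeated clauses, and $1\le k\le v$, one can construct in time $2^{v/k}v^{O(1)}$ a family of $k$ DFAs that accept a common word if and only if the formula is satisfiable.*

*Proof.* Split the variables into $k$ blocks of at most $\lceil v/k\rceil$ variables. A *well-formed* word lists a truth value for every variable, and then chooses one literal from every clause.

The automaton $A_r$ stores its position in the word and the values of the variables in block $r$. It rejects if the word is not well formed, or if some chosen literal has its variable in block $r$ and is false. There are $O(v^3)$ clauses, so $A_r$ has $2^{v/k}v^{O(1)}$ states.

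A word is accepted by all the automata exactly when it describes an assignment together with a true literal in each clause. ∎

**Lemma A.2.** *Let $k(m)=\lceil\sqrt{\log m}\,\rceil$, $s(m)=k(m)\lceil\log m\rceil$ and $K\in\mathrm{NSPACE}(s)$. From an input of length $m\ge2$, one can construct in logarithmic space $k(m)$ DFAs that accept a common word if and only if the input is in $K$.*

*Proof.* Fix a nondeterministic machine for $K$ with a read-only input tape and one work tape. By enlarging the work alphabet, we may assume that it uses at most $s(m)$ work cells. Split these cells into $k(m)$ blocks of $\lceil\log m\rceil$ cells. The DFAs read sequences of transitions of the machine.

Apart from a rejecting sink, a state of $A_r$ records the control state, both head positions and the contents of block $r$. Its initial state is taken from the initial configuration.

On reading a transition, $A_r$ checks the control state and the scanned input symbol. If the work head is in block $r$, it also checks the scanned work symbol. It moves to the sink if a check fails or a head leaves its range, and otherwise updates its record. It accepts when the recorded control state is accepting.

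Every work symbol read is checked by exactly one automaton. By induction on the length of a sequence, all the automata avoid their sinks exactly when the sequence is a computation of the machine. They all accept exactly when this computation is accepting.

Each state is described by $O(\log m)$ bits, so the transition tables can be written in logarithmic space. ∎
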